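\documentclass[reqno]{amsart}
\usepackage{amsfonts,amsmath,amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\sfp}{\mathsf{p}}
\newcommand{\sv}{\mathsf{v}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\jp}[1]{\langle #1\rangle}

\begin{document}
\title[Water waves: weak surface tension]{Global Smooth Gravity-Capillary
Waves in Finite Depth with Weak Surface Tension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The water wave system governs the free surface of an incompressible, inviscid
and irrotational fluid moving under gravity and surface tension. In three
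dimensions, small global solutions were obtained by Deng, Ionescu, Pausader
and Pusateri \cite{DIPP} in infinite depth, and by Wang \cite{Wan1,Wan2} in
finite depth when only one of the two forces acts. Here we treat both forces
above a flat bottom. For every Bond number $0<\beta<1/3$, small, smooth and
localized data lead to global solutions, and these solutions scatter.
\end{abstract}

\maketitle
\tablecontents

\section{Introduction and Formulation}

\subsection{The gravity-capillary system in finite depth}

A layer of water at rest on a flat bottom is one of the basic equilibria of
fluid mechanics. Its small perturbations give rise, in various limits, to the
Boussinesq, Kadomtsev-Petviashvili and Davey-Stewartson equations. We normalize
gravity and depth to $1$, so that the fluid occupies
$\{(x,y)\in\R^2\times\R:-1<y<h(t,x)\}$. The velocity potential $\phi$ is
harmonic, with $\partial_y\phi=0$ at the bottom. If $\psi$ is its trace on the
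surface, the equations of motion are (see \cite{Lan})
\begin{equation}\label{WW}
\begin{split}
\partial_th&=G(h)\psi,\\
\partial_t\psi&=-h+\beta\dv\frac{\nabla h}{\sqrt{1+|\nabla h|^2}}
-\frac{|\nabla\psi|^2}2
+\frac{(G(h)\psi+\nabla h\cdot\nabla\psi)^2}{2(1+|\nabla h|^2)}.
\end{split}
\end{equation}
Here $G(h)\psi=(\partial_y\phi-\nabla h\cdot\nabla\phi)|_{y=h}$, and the Bond
number $\beta$ measures surface tension. The range $\beta<1/3$ is called weak
surface tension. For water, it covers all depths above about five millimeters.
The system is Hamiltonian \cite{Zak}, with energy
\begin{equation}\label{Ham}
\mathcal H=\int_{\R^2}\mathsf e\,dx,\qquad
\mathsf e=\frac12\int_{-1}^h|\nabla_{x,y}\phi|^2dy+\frac{h^2}2
+\beta\big(\sqrt{1+|\nabla h|^2}-1\big),
\end{equation}
and its dispersion relation is
\begin{equation*}
\Lambda(r)=\sqrt{(1+\beta r^2)g(r)},\qquad g(r)=r\tanh r,\qquad r=|\xi|.
\end{equation*}

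In infinite depth, small global solutions are known for each combination of
forces. Gravity waves were treated by Germain, Masmoudi and Shatah \cite{GMS1}
and by Wu \cite{Wu}, capillary waves in \cite{GMS2}, and gravity-capillary
waves by Deng, Ionescu, Pausader and Pusateri \cite{DIPP}. For gravity waves,
see also the recent work of Ifrim, Pineau and Tataru \cite{IPT} on rough
nonlocalized data. Above a flat bottom, Wang proved global regularity for
gravity alone \cite{Wan1} and for surface tension alone \cite{Wan2}. The case
$0<\beta<1/3$ of \eqref{WW} is raised in the introduction of \cite{Wan2}, and
to our knowledge it has remained open. It has the slow decay and the
resonances of \cite{DIPP} together with the degenerate low frequencies of
\cite{Wan1}. It also has a resonance between long and short waves \cite{DR}
which occurs in neither of these problems.

We settle this case. Let $\Lambda=\Lambda(|\nabla|)$, and introduce the
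canonical unknown
\begin{equation}\label{Defz}
z=a(|\nabla|)h+i\,a(|\nabla|)^{-1}\psi,\qquad
a(r)=\Big(\frac{1+\beta r^2}{g(r)}\Big)^{1/4}.
\end{equation}
Let $\Omega=x_1\partial_2-x_2\partial_1$, and let $Z^\gamma$ denote a product
of $|\gamma|$ fields among $\partial_1,\partial_2,\Omega$. For a function space
$E$, set
\begin{equation*}
\|u\|_{l,E}=\sum_{|\gamma|\le l}\|Z^\gamma u\|_E,\qquad
\|u\|_l=\|u\|_{l,L^2},\qquad
\|u\|_Y=\sum_{|\gamma|\le 2n}\|\jp xZ^\gamma u\|_{L^2}.
\end{equation*}

\begin{theorem}\label{MainThm}
Let $0<\beta<1/3$. There are an integer $n$ and constants
$\alpha,\bar\eps,C>0$, depending only on $\beta$, with the following property.
If $h_0,\psi_0$ are real Schwartz functions and
$\eps_0=\|h_0\|_Y+\|\psi_0\|_Y\le\bar\eps$, then \eqref{WW} has a unique
solution in $C([0,\infty);H^\infty\times H^\infty)$ with data $(h_0,\psi_0)$.
It satisfies $\|z(t)\|_n\le C\eps_0(1+t)^{C\eps_0}$ and
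\begin{equation*}
\|(h,\nabla\psi)(t)\|_{W^{3,\infty}}
+\|(h,\nabla\psi)\|_{L^2([t,\infty);W^{3,\infty})}\le C\eps_0(1+t)^{-\alpha/2}.
\end{equation*}
Moreover, there is $z_\infty$ such that
\begin{equation*}
\|z(t)-e^{-it\Lambda}z_\infty\|_{n/2}\le C\eps_0(1+t)^{-\alpha}.
\end{equation*}
\end{theorem}

No exceptional Bond numbers are removed, and $\int h_0$ need not vanish. The
exponent $\alpha$ that we obtain is small and certainly not optimal. We do not
discuss $\beta\ge1/3$.

Several other aspects of \eqref{WW} have been studied. The local theory we use
is due to Alazard, Burq and Zuily \cite{ABZ} and to de Poyferr\'e and Nguyen
\cite{PN}. Ming, Zhang and Zhang \cite{MZZ} obtained existence for large finite
times in the long wave regime. Feola, Montalto and Murgante \cite{FMM} studied
quadratic lifespans by a quasi-resonant normal form. Buffoni, Groves and
Wahl\'en \cite{BGW} constructed fully localized solitary waves of small
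amplitude for $0<\beta<1/3$, so small amplitude alone does not imply decay.

\subsection{Presentation of the paper}

Our starting point is the work of Guo and Pausader \cite{GP} on the
Euler-Poisson system for ions. As in that system, we have
$\Lambda(r)=r-cr^3+O(r^5)$ with $c>0$. The quadratic phase at collinear
frequencies of lengths $r_0,r_1,r_2$ therefore degenerates like
\begin{equation}\label{Defp}
\sfp=\min(r_0,1)\min(r_1,1)\min(r_2,1).
\end{equation}
The idea of \cite{GP} is to pay for this factor with the derivative in front
of the nonlinearity and with a negative Sobolev norm of the solution. That same
derivative allows one to propagate the negative norm. In our case $z\in L^2$ is
an $\dot H^{-1/2}$ condition on the long waves, and the quadratic symbol in the
variable $z$ has size $\sfp^{1/2}$.

In \cite{GP}, the quotient of $\sfp$ by the phase is bounded. Here it is not,
since the phase vanishes on a hypersurface. We integrate over this
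hypersurface, using as coordinates the sides of the triangle formed by the
three frequencies. The resulting kernel is $(\sfp/\sd)^{1/2}$, where $\sd$ is
the defect in the triangle inequality. The estimate that replaces the one in
\cite{GP} is $\sfp\lesssim|\nabla\sd|$. It gives a trilinear bound in which two
of the three waves are arbitrary in $L^2$ (Theorem \ref{MultThm}).

The second difficulty is the energy estimate. Because $\Lambda$ has an
inflection point, linear waves decay only like $t^{-5/6}$. In \cite{DIPP} this
is overcome by an oscillatory integral estimate, which rests on an explicit
nondegeneracy property of the resonant set. We do not use such a property.
Instead, at each modulation we split the solution into a part that decays like
$1/t$ and a part that is small in the trilinear bound. The contributions of the
different modulations are then summable, and the energy grows by a factor
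$1+O(\eps_0)$ on each dyadic time interval.

The third difficulty is that the space-time resonances depend on $\beta$, and
we only know that they are of finite type. We use a Morrey norm in the
frequency variable, with a variable exponent. A consistent choice of exponent
exists because each frequency has at most one collinear resonant partner, and
because these resonances send waves to higher frequencies.

Several tools come from other works. Normal forms go back to Shatah \cite{Sha}.
Modulation norms go back to Bourgain \cite{Bou}, and they are used on frequency
dependent time scales in \cite{IKT}. Strichartz estimates with angular
regularity are studied in \cite{CL}, and radial ones are combined with a normal
form in \cite{GN}. Energy estimates for water waves based on time derivatives
and on the Hessian of $\mathcal H$ appear in \cite{RT}. The use of many
rotation fields, and the gain of derivatives on the resonant set in Lemma
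\ref{LemNF}, follow \cite{DIPP}. Our variable exponent is related to the
separation of resonances of Germain \cite{Ger}.

Section \ref{SecLin} contains the linear estimates, and Section \ref{SecNF} the
normal form. The trilinear bounds are proved in Section \ref{SecMult}. We
estimate the energy in Section \ref{SecEnergy} and the profile in Section
\ref{SecEnd}, where the proof is completed.

\subsection{Notations and preliminary results}

Implicit constants and constants $C$ may depend on $\beta$ and $n$. We write
$C_0$ for absolute constants, which may change from line to line. We fix a
small absolute constant $\eta>0$, and an even cutoff $\chi\in
C_c^\infty(-2,2)$ with $0\le\chi\le1$ and $\chi=1$ on $[-1,1]$. We set
$\jp x=(1+|x|^2)^{1/2}$, $\jp{u,v}=\operatorname{Re}\int u\bar v$ and
$\cL=\partial_t+i\Lambda$.

The Littlewood-Paley projectors are $P_M$, $M\in2^{\mathbb Z}$. The
inhomogeneous ones are $P_1'=P_{\le1}$ and $P'_M=P_M$ for $M>1$. We write
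$B^s_p$ for the Besov space $B^s_{p,2}$, and
\begin{equation*}
\|u\|_S=\sum_M(1+M^{-1/2})\|P_Mu\|_{L^\infty}.
\end{equation*}
Since $\|u\|_l\simeq\|(1-\Delta-\Omega^2)^{l/2}u\|_{L^2}$, these norms can be
interpolated in $l$.

In the variable \eqref{Defz}, the system reads
$\partial_tz=-i\nabla\mathcal H(z)$, where the gradient is taken with respect
to $\jp{\cdot,\cdot}$.

\begin{lemma}\label{LemExp}
If $\|z\|_{W^{6,\infty}}$ is small, then \eqref{WW} takes the form
\begin{equation}\label{Eqz}
\cL z=\cN=\sum_{j\ge2}\cN_j(z,\dots,z).
\end{equation}
Each $\cN_j$ is symmetric and real multilinear, and commutes with translations
and rotations. If $|s|\le3$, $1\le p,p_i\le\infty$ and $1/p=\sum1/p_i$, then
$v=\cN_j(u_1,\dots,u_j)$ satisfies
\begin{equation}\label{Multi}
\|v\|_{B^s_p}+\sup_{M\le1}M^{-1/2}\|P_Mv\|_{L^p}
\le C^j\|u_1\|_{B^{s+3/2}_{p_1}}\prod_{i\ge2}\|u_i\|_{W^{6,p_i}}.
\end{equation}
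\end{lemma}

\begin{proof}
For $-1<y<0$, let $V$ be the full gradient of $\phi(x,y+(1+y)h(x))$. The field
$(1+\mathsf P)V$ is divergence free, where
\begin{equation*}
\mathsf P=\begin{pmatrix}h\,\mathrm{Id}&-(1+y)\nabla h\\
-(1+y)\nabla h^{T}&\dfrac{(1+y)^2|\nabla h|^2-h}{1+h}\end{pmatrix}.
\end{equation*}
Its third component vanishes at $y=-1$ and equals $G(h)\psi$ at $y=0$. Hence
$-G(h)\psi$ is also the divergence of the vertical integral of its horizontal
part. We have $V=V_0-\mathbb P(\mathsf PV)$, with
\begin{equation*}
V_0=\nabla_{x,y}\frac{\cosh((1+y)|\nabla|)}{\cosh|\nabla|}\psi.
\end{equation*}
Here $\mathbb PF=\nabla_{x,y}u$, where $\Delta_{x,y}u=\dv F$, $u=0$ at $y=0$,
and $\partial_yu=F_3$ at $y=-1$. After a Fourier transform in $x$, the Green
function of this problem is
\begin{equation*}
\frac{\cosh(r(1+\min(y,y')))\sinh(r|\max(y,y')|)}{r\cosh r},
\end{equation*}
which is smooth in $\xi$. Thus $\mathbb PF-F_3e_3$ is an integral operator in
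$y$. Localized by $P'_M$, its kernel is a convolution in $x$ with $L^1$ norm
$O(Me^{-cM|y-y'|})$. It follows that $\mathbb P$ is bounded for the norms
\begin{equation*}
\Big(\sum_{M\ge1}M^{2s}\sup_y\|P'_MF(\cdot,y)\|_{L^p}^2\Big)^{1/2},
\qquad s\in\R,\quad1\le p\le\infty.
\end{equation*}
The same norm of $V_0$ is bounded by $\|\nabla\psi\|_{B^s_p}$. These norms obey
the usual product rule $B^s_{p_1}\cdot B^{s'}_{p_2}\subset B^s_p$, valid when
$s'>|s|$ or $s'=s>0$.

The Neumann series for $V$ now expands $G(h)\psi$, and the vertical integral
above, in multilinear operators of order zero in $(h,\nabla h,\nabla\psi)$. The
operator of degree $j$ has norm at most $C^j$. We insert this in \eqref{WW}.
The multipliers $a^{-1}$ and $\xi a$ have orders $-1/4$ and $5/4$ at infinity,
and both are symbols of size $r^{1/2}$ at the origin. So $z\in B^{s+3/2}_p$
gives $\nabla\psi\in B^{s+1/4}_p$ and $h\in B^{s+7/4}_p$, and \eqref{Multi}
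follows.
\end{proof}

When we differentiate \eqref{Eqz}, we use the Leibniz rule and take for $u_1$
the factor with the most derivatives. The number of terms grows polynomially in
$j$, which does not affect convergence.

\begin{lemma}\label{LemLocal}
Schwartz data with $\|z\|_{W^{6,\infty}}$ small give a unique local solution of
\eqref{WW}. It can be continued, and remains of Schwartz class, as long as
$\|z\|_{W^{6,\infty}}$ stays small.
\end{lemma}

\begin{proof}
By \cite{ABZ} and the blow-up criterion of \cite{PN}, data in $H^\infty$ give a
unique $H^\infty$ solution. It continues as long as $h\ge-1/2$ and
$\|(h,\nabla\psi)\|_{W^{3,\infty}}$ stays bounded.

Let $U=(h,\psi)$ and $w=\jp x^N\jp{x/R}^{-N}$. In these unknowns all the
multipliers are smooth, so the preceding proof works with the weight $w$,
uniformly in $R\ge1$. For the same reason, the linear flow maps weighted $H^s$
to weighted $L^2$ if $s=s(N)$ is large. On a compact time interval, the
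weighted $H^s$ norm of the nonlinearity is at most a constant times
\begin{equation*}
\|w^{1/2}U\|_{H^{s+C}}^2\lesssim\|wU\|_{L^2}\|U\|_{H^{2s+2C}}.
\end{equation*}
We apply Gronwall's lemma, let $R\to\infty$ and interpolate.
\end{proof}

\section{Linear Decay}\label{SecLin}

\begin{lemma}\label{LemShape}
The function $\Lambda''$ has exactly one zero $r_c$ in $(0,\infty)$, and this
zero is simple. Moreover, $\Lambda'(0)=1$, $\Lambda'''(0)<0$ and
$\Lambda'(r)\simeq\jp r^{1/2}$.
\end{lemma}

\begin{proof}
Only the first assertion needs a proof. With $x=2r$ and $y=\beta r^2$, the
quantity $4r^2(1+y)^2\sinh^2(x)\Lambda''/\Lambda$ equals
\begin{equation*}
(3y^2+6y-1)\sinh^2x+2x(1+y)(1+3y)\sinh x-x^2(1+y)^2(2\cosh x-1).
\end{equation*}
Its Taylor series is
\begin{equation*}
\sum_{j\ge4,\ j\text{ even}}
\Big(-A_j+\frac\beta4B_j+\frac{\beta^2}{16}D_j\Big)\frac{x^j}{j!},
\qquad B_j=\frac{j!\,B'_{j-2}}{(j-2)!},\quad D_j=\frac{j!\,D'_{j-4}}{(j-4)!}.
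\end{equation*}
Here $B'_2=24$, $D'_0=0$, $D_2'=16$, and for $j\ge4$,
\begin{equation*}
A_j=2^{j-1}+2j(j-2),\quad B'_j=3\cdot2^j-4j(j-3),\quad
D'_j=3\cdot2^{j-1}-2j(j-4).
\end{equation*}
The sequence $B_j/A_j$ starts with $12,12,30$, and $D_j/A_j$ starts with
$0,72,180,540$. From there on both increase to infinity, because for $j\ge6$ we
have $A_{j+2}\le4A_j$, $B'_{j+2}\ge4B'_j>0$ and $D'_{j+2}\ge4D_j'>0$.

Since $\beta<1/3$, the coefficients are negative at first and change sign
exactly once. After division by a suitable power of $x$, the series therefore
has a positive derivative on $(0,\infty)$. It is negative for small $x$ and
positive for large $x$.
\end{proof}

For $R\ge1$, let $\Pi_R$ be the multiplier with symbol
\begin{equation*}
\chi(R^{-\eta}r)\big(1-\chi(R^\eta r)\big)\big(1-\chi(R^\eta(r-r_c))\big).
\end{equation*}

\begin{proposition}\label{PropLin}
For $T\ge1$,
\begin{equation}\label{Strich}
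\|e^{-it\Lambda}u\|_{L^2([0,4T];S\cap L^{10})}\lesssim\log^2(2T)\|u\|_{C_0}.
\end{equation}
If $u$ is supported in $|x|\le2R$ and $t\ge R^{3/2}/2$, then
\begin{equation}\label{Decay}
\|e^{-it\Lambda}\Pi_Ru\|_S\lesssim R^{0.51}t^{-1}\|u\|_{C_0}.
\end{equation}
\end{proposition}

\begin{proof}
It suffices to treat the angular mode $\ell$, with a loss $\jp\ell^{C_0}$ that
we omit. On this mode, $e^{-it\Lambda}\mathfrak m(|\nabla|)$ has the kernel
\begin{equation*}
K(t,\rho,\rho')=\int_0^\infty e^{-it\Lambda(r)}J_\ell(r\rho)J_\ell(r\rho')
\mathfrak m(r)\,r\,dr
\end{equation*}
with respect to $\rho'd\rho'$. Stationary phase in Bessel's integral gives
$J_\ell(s)=\sum_\pm e^{\pm is}b_\pm(s)$, where
$|b_\pm^{(j)}(s)|\lesssim\jp\ell^{C_0}\jp s^{-1/2-j}$ for $j\le2$.

For \eqref{Decay} we may assume that $t$ is large, so that $\rho'\ll t$. If
$\rho\gtrsim t$, we use van der Corput's lemma and
$|\Lambda''|\gtrsim R^{-\eta}$. If $\rho\ll t$, we integrate by parts once. In
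both cases $|K|\lesssim R^{C_0\eta}t^{-1}\rho'^{-1/2}$, also after localizing by
$P_M$. The Cauchy-Schwarz inequality in $\rho'$ gives \eqref{Decay}, since
$\eta$ is small.

For \eqref{Strich}, consider a frequency $M\le1$. Let $D$ be the annulus
$|x|\simeq\bar\rho$, where $\bar\rho\ge1/M$ is dyadic, or the disc when
$\bar\rho=1/M$. On $D\times D$, Lemma \ref{LemShape} and van der Corput's lemma
give
\begin{equation*}
|K|\lesssim M\bar\rho^{-1}\jp{M^3t}^{-1/3}.
\end{equation*}
For $|t|\gg\bar\rho$, two integrations by parts give
$|K|\lesssim M\bar\rho^{-1}(Mt)^{-2}$. The $TT^*$ argument yields the first of
the two bounds
\begin{equation*}
\begin{split}
\|e^{-it\Lambda}P_Mu\|_{L^2_tL^\infty(D)}
&\lesssim M^{1/2}\jp{M^3\bar\rho}^{-1/6}\|u\|_{L^2},\\
\|e^{-it\Lambda}P_Mu\|_{L^2_tL^2(D)}&\lesssim\bar\rho^{1/2}\|u\|_{L^2}.
\end{split}
\end{equation*}
The second follows from Plancherel's theorem in $t$, as $\Lambda'\gtrsim1$.
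Summing in $\bar\rho$, we get the constant $M^{1/2}\log(2/M)$ in
$L^2_tL^\infty$. Interpolating first, we get the constant $M^{1/10}$ in
$L^2_tL^{10}$.

For $M>1$ the same argument loses a factor $M^{C_0}$. In the $S$ norm, the
frequencies $M\le1/T$ are summed by Bernstein's inequality. This proves
\eqref{Strich}.
\end{proof}

\section{Normal form transformation}\label{SecNF}

Write $Q=\cN_2$, $u^+=u$ and $u^-=\bar u$. Given signs
$\iota_0,\iota_1,\iota_2$ and a symbol $\mathfrak m$, define
\begin{equation*}
\cT_{\mathfrak m}(u_0,u_1,u_2)=\int_{\xi_0+\xi_1+\xi_2=0}\mathfrak m
\prod_{j=0}^2\widehat{u_j^{\iota_j}}(\xi_j),\qquad
\Phi=\sum_{j=0}^2\iota_j\Lambda(r_j),\qquad r_j=|\xi_j|.
\end{equation*}
The cubic part of $\mathcal H$ is
$\frac12\int h\big(|\nabla\psi|^2-(g(|\nabla|)\psi)^2\big)dx$. Hence
$\jp{iQ(u_0,u_1),u_2}$ is a constant multiple of
$\sum_\iota\cT_q(u_0,u_1,u_2)$, where
\begin{equation}\label{Defq}
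q=\sum_{\text{cyclic}}\iota_1\iota_2\frac{a(r_1)a(r_2)}{a(r_0)}
\big(\xi_1\cdot\xi_2+g(r_1)g(r_2)\big),\qquad
|q|\lesssim\sfp^{1/2}\max_j\jp{r_j}^3.
\end{equation}

When $r_0$ is bounded and $r_1$ is large, $q$ has order one in $r_1$. A normal
form reduces the order to one half.

\begin{lemma}\label{LemNF}
We have $q=\Phi b+q'$, with
\begin{equation}\label{qprime}
|q'|\lesssim\sfp^{1/2}\jp{r_0}^{C_0}\jp{r_1}^{1/4}\jp{r_2}^{1/4}.
\end{equation}
Suppose that $u_j$ has spectrum in $\jp\xi\simeq M_j$ for $j=1,2$. Let
$M=\min(M_1,M_2)$ and $\varrho=(M/\max(M_1,M_2))^{20}$. Then
\begin{equation}\label{Holder}
M^{-1}|\cT_q|+M^{-1/2}\big(|\cT_{q'}|+|\cT_b|\big)
\lesssim\varrho\,\|u_0\|_{C_0,S}\|u_1\|_{L^2}\|u_2\|_{L^2}.
\end{equation}
\end{lemma}

\begin{proof}
We take
\begin{equation*}
b=(1-\chi(r_1))(1-\chi(r_2))\,\iota_0\,a(r_0)\cdot
\begin{cases}-2r_1/\Lambda'(r_1)&\text{if }\iota_1\ne\iota_2,\\
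g(r_0)r_1/\Lambda(r_1)&\text{if }\iota_1=\iota_2.\end{cases}
\end{equation*}
Suppose first that $r_1,r_2\lesssim\jp{r_0}$. Then \eqref{qprime} follows from
\eqref{Defq}, from $g(r_0)\le r_0^2$, and from the bound
$|\Phi|\lesssim r_0\jp{r_0}$ when $\iota_1\ne\iota_2$. All the symbols are sums
of tensor products, which gives \eqref{Holder} in this region. The factor
$\varrho$ costs derivatives of $u_0$.

Now let $r_0\simeq N$ and $r_1\simeq M\gg\jp N$. Write $O(c)$ for a symbol
whose derivatives in $N\partial_{\xi_0}$ and $M\partial_{\xi_1}$, up to order
ten, are $\lesssim c\jp N^{C_0}$. The kernel of such a symbol has $L^1$ norm
$\lesssim c\jp N^{C_0}$. We have $a(r_1)/a(r_2)=1+O(N/M)$, and
\begin{equation*}
\xi_1\cdot\xi_2+r_1r_2=\tfrac12\big(r_0^2-(r_1-r_2)^2\big).
\end{equation*}
Also, $g(r)-r$ is exponentially small for large $r$. Consequently,
\begin{equation*}
q=\iota_0a(r_0)\big[(\iota_1-\iota_2)\,\xi_0\cdot\xi_1
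+(\iota_1+\iota_2)g(r_0)r_1\big]+O(N^{1/2}M^{1/2}).
\end{equation*}
If $\iota_1\neq\iota_2$, then
$\Phi=-\iota_1\Lambda'(r_1)r_1^{-1}\xi_0\cdot\xi_1+O(N)$. If $\iota_1=\iota_2$,
then $\Phi=2\iota_1\Lambda(r_1)+O(NM^{1/2})$. In both cases
$q'=O(N^{1/2}M^{1/2})$ and $b=O(N^{-1/2}M^{1/2})$.
\end{proof}

We also separate the rapidly oscillating part of the profile
$f(t)=e^{it\Lambda}z(t)$. Let $\varphi$ be a real even Schwartz function with
$\hat\varphi=1$ on $[-\frac12,\frac12]$ and $\hat\varphi=0$ outside $[-1,1]$.
Set $\varphi_\mu(t)=\mu\varphi(\mu t)$. Let $\mu_0=\sigma_0/10$, where
$\sigma_0$ is the constant of Lemma \ref{LemGeom} below. For
$I=[t_0,t_1]\subset[T,2T]$, define
\begin{equation*}
f_{I,\tau}=\int_Ie^{-i\tau t}\partial_tf(t)\,dt,\qquad
H=\varphi_{\mu_0}*\mathbf 1_{[0,2T]}.
\end{equation*}
Then $z=z^\circ+z^*$ on $I$, where
\begin{equation}\label{Split}
\begin{split}
z^\circ(t)&=e^{-it\Lambda}f(t_0)+\frac1{2\pi}\int_{|\tau|\le\mu_0}
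\hat H(\tau)e^{i\tau t}e^{-it\Lambda}f_{I,\tau}\,d\tau,\\
z^*(t)&=\int_I(\mathbf 1_{[0,2T]}-H)(t-s)\,e^{-i(t-s)\Lambda}\cN(s)\,ds.
\end{split}
\end{equation}
We have $\|\hat H\|_{L^1}\lesssim\log(2T)$. On $[-T,T]$, the function
$\mathbf 1_{[0,2T]}-H$ decays rapidly, uniformly in $T$. So $z^*$ is a quadratic
correction. The function $z^\circ$ is defined for all times. We call its two
terms the free part and the modulated part.

\section{Trilinear Multiplier Theorem}\label{SecMult}

\subsection{Multiplier Analysis}

Let $k$ be the inverse of the odd extension of $\Lambda$. It is odd and
analytic, with $k'(0)=1$ and $k'''(0)>0$. By Lemma \ref{LemShape}, $k''>0$ on
$(0,\omega_c)$ and $k''<0$ on $(\omega_c,\infty)$, where
$\omega_c=\Lambda(r_c)$, and $k'''(\omega_c)\ne0$. At infinity,
$k'\simeq\omega^{-1/3}$ and $k''\simeq-\omega^{-4/3}$. There is thus a unique
$\omega_*>\omega_c$ with $k'(\omega_*)=1$. Waves of this frequency travel with
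the long waves.

Collinear resonances are the solutions $s,t>0$ of $k(s+t)=k(s)+k(t)$.

\begin{lemma}\label{LemRes}
The resonances are the pairs $(s,s^\dagger)$ with $0<s<\omega_*$, where
$s\mapsto s^\dagger$ is a decreasing analytic involution of $(0,\omega_*)$.
They satisfy
\begin{equation}\label{TopFast}
k'(s+s^\dagger)<\min\big(k'(s),k'(s^\dagger)\big).
\end{equation}
There are $s_0>0$ and $N_0\ge2$ with the following properties. If $s\le s_0$,
then $k'(s)\ne k'(s^\dagger)$. If $s_0\le s\le s_0^\dagger$, then
$x\mapsto k(s+x)+k(s^\dagger-x)$ has a nonzero derivative at $0$ of some order
between $1$ and $N_0$.
\end{lemma}

\begin{proof}
Fix $s$, and let $F(t)=k(s+t)-k(s)-k(t)$. Then $F(0)=0$, $F(\infty)=-k(s)$ and
$F'(0)=k'(s)-1$. The derivative $F'$ is positive when $s+t\le\omega_c$ and
negative when $t\ge\omega_c$, and it is strictly decreasing in between. So $F$
has no positive zero if $s\ge\omega_*$. If $s<\omega_*$ it has exactly one, at
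which $F'<0$. Symmetry in $(s,t)$ and the implicit function theorem give the
first assertion and \eqref{TopFast}.

As $s\to0$, we have $s^\dagger\to\omega_*$, and the resonance equation gives
\begin{equation*}
k'(s^\dagger)-k'(s)=-\tfrac s2k''(s^\dagger)+O(s^2)\ne0.
\end{equation*}
Finally, $k(s+x)+k(s^\dagger-x)$ is analytic, is positive at $x=0$, and tends
to $0$ at infinity. Hence it is not constant, and $N_0$ exists by compactness.
\end{proof}

We now define the variable exponent. Fix $y_0\in(s_0^\dagger,\omega_*)$, and set
$s^\dagger=0$ for $s\ge\omega_*$ and $0^\dagger=\omega_*$. For a large constant
$B$, let
\begin{equation*}
\theta(\omega)=\Theta\big(\max(|\omega|,|\omega|^\dagger)\big),\qquad
\Theta(y)=\tfrac1{20}e^{-B\min(y,y_0)}.
\end{equation*}
The function $\theta$ is Lipschitz. It equals its minimum $\underline\theta$
near $0$ and for $|\omega|\ge y_0$. If $B$ is large enough, then
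\begin{equation}\label{Theta}
\begin{split}
\theta(s+s^\dagger)&\le\theta(s)=\theta(s^\dagger)\qquad(0<s<\omega_*),\\
N_0\,\theta(s+s^\dagger)&\le\theta(s)\qquad(s_0\le s\le s_0^\dagger).
\end{split}
\end{equation}
Let $\theta'(\omega)=\theta(\omega)$ for $|\omega|\le2\omega_*+1$, and
$\theta'(\omega)=\frac23\underline\theta$ otherwise. Also set
$\vartheta=\underline\theta/10$ and $\nu=\vartheta/N_0$.

On the plane $\omega_0+\omega_1+\omega_2=\sigma$, put $r_j=|k(\omega_j)|$, and
order these numbers as $r_{\min}\le r_{\rm med}\le r_{\max}$. Define
\begin{equation*}
\sd=r_{\min}+r_{\rm med}-r_{\max},\qquad L=\min(r_{\min},1),\qquad
\Sigma=\{0<\sd\le c_0L\}.
\end{equation*}
On $\Sigma$ we have $r_{\max}-r_{\rm med}\ge0.9\,r_{\min}$, and
$\sd=\sum\epsilon_jk(\omega_j)$. Here $\epsilon_j$ is the sign of $\omega_j$,
reversed for the longest side. We treat each of the finitely many choices of
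signs and of the longest side separately.

A \emph{line} will mean a line of the plane on which one coordinate $\omega_j$
is constant. The derivative $\partial_{(j)}\sd$ along it is
$\pm(\epsilon_ik'(\omega_i)-\epsilon_lk'(\omega_l))$, where $i,l$ are the other
two indices. We set $\sv=\max_j|\partial_{(j)}\sd|$.

\begin{lemma}\label{LemGeom}
If $c_0$ and $\sigma_0$ are small, the following holds for
$|\sigma|\le\sigma_0$.
\begin{itemize}
\item[(a)] $\sfp\lesssim\sv\lesssim1$ on $\Sigma$.
\item[(b)] On the intersection of $\Sigma$ with any line, $\sd$ takes each
value at most $C$ times.
\item[(c)] Let $y\in\R$, $0<\delta\le2c_0$, $0<\lambda\lesssim1$ and $K\ge1$.
The set of $\omega\in\Sigma$ with
\begin{equation*}
|\omega_0-y|\le\delta,\quad\sd\le\delta,\quad\sfp\ge\lambda\sv,\quad
K\le\min(\jp{\omega_1},\jp{\omega_2})\le2K
\end{equation*}
is covered by $C$ discs. Each disc has its center $\omega'$ in the set and has
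radius $CK^2\lambda^{-1}\delta^\varsigma$, where $1/N_0\le\varsigma\le1$ and
\begin{equation}\label{ExpCond}
\varsigma\big(\theta'(\omega_1')+\theta'(\omega_2')\big)\ge\theta(\omega_0').
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
We choose small constants in the order $c_1\gg c_2\gg c_0,\sigma_0$, and
distinguish three regions. In each of them we cover a given line by $O(1)$
intervals, on each of which some derivative of $\sd$, of order $j\le N_0$, does
not vanish. Then (b) follows from Rolle's theorem. Where this derivative is at
least $c$ in absolute value, the set $|\sd|\lesssim\delta$ consists of $O(1)$
intervals of length $O((\delta/c)^{1/j})$.

To prove (c) in a region, pick a point of the set at which $L$ is at least half
of its supremum. Take the line through it on which $\omega_0$ is constant. Since
$k'$ is bounded, the whole set lies within $O(\delta)$ of the part of this line
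where $|\sd|\lesssim\delta$. It therefore suffices to study this line, on which
$c=\omega_1+\omega_2$ is fixed.

\medskip
\textbf{Case 1. The region $r_{\max}\le c_1$.} Here $\theta=\underline\theta$ at
all three coordinates. Comparing the longest and the shortest side gives
$\sv\gtrsim r_{\max}^2$, while $\sfp\simeq Lr_{\max}^2$. So (a) holds, and
$\lambda\lesssim L$.

If $\epsilon_1\neq\epsilon_2$, then $|\partial_{(0)}\sd|\gtrsim1$. If
$\epsilon_1=\epsilon_2$, then either $\omega_1,\omega_2$ have the same sign, or
one of $r_1,r_2$ is the longest side. In both cases $|c|\gtrsim L$, and
\begin{equation*}
|\partial_{(0)}^2\sd|=|k''(\omega_1)-k''(\omega_1-c)|\gtrsim L\gtrsim\lambda.
\end{equation*}
We can take $\varsigma=1/2$.

\medskip
\textbf{Case 2. The region $r_{\max}\ge c_1$, $r_{\min}\le c_2$.} The
coordinates of the two long sides have opposite signs, so they have the same
$\epsilon_j$. Their lengths differ by an amount comparable to $L$. If $r_0$ is
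the short side, it follows that $L\lesssim|c|\lesssim c_2$, and
$|\partial_{(0)}\sd|=|k'(\omega_1)-k'(\omega_1-c)|$. Hence
\begin{equation}\label{Short}
\begin{split}
|\partial_{(0)}^2\sd|&\gtrsim L\qquad\text{if }
\big||\omega_1|-\omega_c\big|\le c_1,\\
|\partial_{(0)}\sd|&\gtrsim L\jp{\omega_1}^{-2}\qquad\text{otherwise}.
\end{split}
\end{equation}
Let $D=|\Lambda(r_{\max})-\omega_*|$.

Suppose first that $D\ge c_1$. Then $k'=1+O(L^2)$ on the short side, while
$|k'-1|\gtrsim1$ on the long sides. So $\sv\gtrsim1$ and $\lambda\lesssim L$.
If $r_0$ is long, we take $\varsigma=1$. Then \eqref{ExpCond} holds because
$\theta$ varies by less than $\underline\theta$ between the two long sides. If
$r_0$ is short, then $\theta(\omega_0)=\underline\theta$, and we take
$\varsigma=1/2$ or $\varsigma=1$ according to \eqref{Short}.

Suppose next that $D\le c_1$. Then $\theta=\underline\theta$ at all three
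coordinates. Comparing the long sides gives $\sv\gtrsim L$. Comparing the
longest and the shortest side gives $\sv+L^2\gtrsim D$. Thus
$\sv\gtrsim L+D$, so (a) holds and $D\lesssim L/\lambda$. If $r_0$ is long,
then $|\partial_{(0)}^2\sd|\gtrsim1$, because $k''(0)=0\ne k''(\omega_*)$. If
$r_0$ is short, \eqref{Short} and the bound on $D$ confine the set to an
interval of length
\begin{equation*}
O\big(\min(\delta/L,L/\lambda)\big)=O\big((\delta/\lambda)^{1/2}\big).
\end{equation*}
In both cases we take $\varsigma=1/2$.

\medskip
\textbf{Case 3. The region $r_{\min}\ge c_2$.} We have
$\Lambda(r_{\max})-\Lambda(r_{\rm med})\le\Lambda(r_{\min})+\sigma_0$ and
$\Lambda(r)\le r(1+\sqrt{\beta r})$. Therefore
\begin{equation*}
0.9\inf_{r\ge r_{\rm med}}\Lambda'(r)\le2+\sqrt{\beta r_{\rm med}}.
\end{equation*}
Since $\Lambda'(r)\sim\frac32\sqrt{\beta r}$ at infinity, the region is
bounded. As $c_0,\sigma_0\to0$, it shrinks to a compact set of resonant triples
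$\pm(s,s^\dagger,-s-s^\dagger)$, up to permutation. So (a) follows from
\eqref{TopFast}.

If $r_0$ is not the longest side, we take $\varsigma=1$, by \eqref{TopFast}. If
it is the longest side, we use Lemma \ref{LemRes}. We take $\varsigma=1$ when
$\min(s,s^\dagger)\le s_0$, and $\varsigma=1/N_0$ otherwise. By \eqref{Theta},
the inequality \eqref{ExpCond} is strict at each resonant triple. All these
conditions persist nearby, and compactness ends the proof.
\end{proof}

\subsection{A multiplier theorem for free waves}

To a function $u$ on $\R^2$ we associate the even function
\begin{equation*}
u^\sharp(\omega)=(rk'(\omega))^{1/2}\sup_{|\xi|=r}|\hat u(\xi)|,\qquad
r=|k(\omega)|.
\end{equation*}
With $J$ running over intervals, we define two Morrey norms:
\begin{equation*}
\begin{split}
\|u\|_{\cM}&=\sup_{y\in\R,\ 0<\delta\le1}\delta^{-\theta(y)}\log^4(2/\delta)\,
\|u^\sharp\|_{L^2(y-\delta,y+\delta)},\\
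\|u\|_W&=\sup_J\min(|J|,1)^{-\vartheta}\|\jp\omega^2u^\sharp\|_{L^2(J)}.
\end{split}
\end{equation*}
Both are invariant under $e^{it\Lambda}$. Since $\theta\le1/20$, Sobolev's
inequality on the circle and the Hausdorff-Young inequality give
\begin{equation}\label{HY}
\|u\|_{\cM}+\|u\|_W\lesssim\|u\|_{C_0,L^{5/3}}.
\end{equation}

Let $\zeta(t)$ be a Schwartz function with spectrum in $[-\sigma_0,\sigma_0]$,
and consider
\begin{equation*}
\mathcal J=\int_\R\zeta(t)\,\cT_{\mathfrak m}
\big(e^{-it\Lambda}u_0,e^{-it\Lambda}u_1,e^{-it\Lambda}u_2\big)\,dt.
\end{equation*}

\begin{theorem}\label{MultThm}
{\rm(i)} If $|\mathfrak m|\le\sfp^{1/2}\prod\jp{r_j}^{1/4}$, then
\begin{equation*}
|\mathcal J|\lesssim\|\hat\zeta\|_{L^1}\|u_1\|_{L^2}\|u_2\|_{L^2}
\sum_{d}\min\big(\|u_0\|_{C_0},\,d^\nu\|u_0\|_W\big).
\end{equation*}
The sum is over dyadic $d\le1$. If $\sd\le d_0$ on the support of
$\mathfrak m$, it can be restricted to $d\le2d_0$.

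{\rm(ii)} Let $\mathfrak m=q$, and define $v$ by
$\mathcal J=\int u_0^{\iota_0}v\,dx$. For $y\in\R$ and $0<\delta\le1$,
\begin{equation*}
\|v^\sharp\|_{L^2(y-\delta,y+\delta)}\lesssim\|\hat\zeta\|_{L^1}\,
\frac{\delta^{\theta(y)}}{\log^7(2/\delta)}
\prod_{j=1,2}\big(\|u_j\|_{\cM}+\|u_j\|_{C_0}\big).
\end{equation*}
\end{theorem}

\begin{proof}
We parametrize $(\xi_0,\xi_1,\xi_2)$ by the three lengths, an orientation and a
rotation angle. The Jacobian is $r_0r_1r_2/(2\mathcal A)$, where $\mathcal A$
is the area of the triangle. Heron's formula gives
\begin{equation}\label{Heron}
\mathcal A^2\simeq\sd\,r_0r_1r_2.
\end{equation}
In the variables $\omega_j=\iota_j\Lambda(r_j)$, we have $\Phi=\sum\omega_j$
and $k'(\omega_j)\simeq\jp{r_j}^{-1/2}$. After integration in time, we are
reduced to bounding
\begin{equation}\label{Reduced}
\iint_{\omega_0+\omega_1+\omega_2=\sigma,\ \sd>0}
\Big(\frac\sfp\sd\Big)^{1/2}F_0(\omega_0)F_1(\omega_1)F_2(\omega_2)
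\end{equation}
uniformly for $|\sigma|\le\sigma_0$. In (i), we take $F_0=u_0^\sharp$ and use
the Cauchy-Schwarz inequality in the rotation angle, so that
$\|F_j\|_{L^2}\simeq\|u_j\|_{L^2}$ for $j=1,2$. In (ii), we fix $\xi_0$ and take
$F_j=\jp\omega^2u_j^\sharp$ for $j=1,2$. Then, by duality, $F_0$ is any unit
vector of $L^2(y-\delta,y+\delta)$. We split the integral into the pieces
$d/2<\min(\sd,1)\le d$.

Outside $\Sigma$ the kernel is bounded, so Young's inequality applies with any
one of the factors in $L^1$. In (ii), we use
$\|F_0\|_{L^1}\lesssim\delta^{1/2}$. In (i), we put $F_0$ in $L^1$ if
$d\ge c_0$. If $d<c_0$, one of the coordinates is $O(d)$, and we gain
$d^{1/2}$. These contributions are acceptable.

In $\Sigma$, we split further into pieces $E$ on which
$\lambda\le\sfp/\sv\le2\lambda$. By Lemma \ref{LemGeom}(a), only dyadic
$\lambda\lesssim1$ occur. By (b), the integral of $|\partial_{(j)}\sd|$ over
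the part of a line $\{\omega_j=\text{const}\}$ that lies in $E$ is $O(d)$. Hence
\begin{equation*}
\iint_E\Big(\frac{|\partial_{(1)}\sd|}d\Big)^{1/2}F_0F_1F_2
\lesssim\|F_1\|_{L^2}\Big(\iint_EF_0^2F_2^2\Big)^{1/2},
\end{equation*}
and the same holds with $1$ and $2$ exchanged. Since
$\sv\le|\partial_{(1)}\sd|+|\partial_{(2)}\sd|$, the contribution of $E$ to
\eqref{Reduced} is at most a constant times
\begin{equation}\label{Basic}
\lambda^{1/2}\|F_1\|_{L^2}\|F_2\|_{L^2}\sup_{\ell}\|F_0\|_{L^2(E\cap\ell)}.
\end{equation}
Here $\ell$ runs over the lines on which $\omega_1$ or $\omega_2$ is constant.

The supremum is at most $\|F_0\|_{L^2}$. By (c), with the indices permuted and
$\delta=d$, it is also bounded by
\begin{equation*}
C\sum_{K\text{ dyadic}}K^{-2}\big(K^2\lambda^{-1}d^{1/N_0}\big)^\vartheta
\|u_0\|_W\lesssim\lambda^{-\vartheta}d^\nu\|u_0\|_W.
\end{equation*}
Summing in $\lambda$, we obtain (i).

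For (ii), normalize the norms of $u_1,u_2$ to be $1$. Let $J$ be an interval of
center $\omega'$ and radius $R\rho$, where $R\gtrsim1$, $\rho\le1$ and
$\jp{\omega'}\ge K$. Then, for $j=1,2$,
\begin{equation*}
\|F_j\|_{L^2(J\cap\{\jp\omega\ge K\})}\lesssim
K^{-1}R^{1/10}\rho^{\theta'(\omega')}\log^{-4}(2/\rho).
\end{equation*}
For $|\omega'|\le2\omega_*+1$, this follows from the $\cM$ norm, or from the
$L^2$ norm if $R\rho>1$. For larger $\omega'$ we interpolate with the norm
$\|u_j\|_{C_0}$, which is the reason for introducing $\theta'$.

Now restrict $F_1$ and $F_2$ to the projections of one of the discs in (c). By
\eqref{ExpCond}, and since $\theta$ is Lipschitz, the product of their norms is
at most
\begin{equation}\label{Disc}
CK^{-1}\lambda^{-1/5}\delta^{\theta(y)}\log^{-8}(2/\delta).
\end{equation}
We distinguish three ranges of $d$.
\begin{itemize}
\item If $\delta^{1/\nu}\le d\le\delta$, we combine \eqref{Basic} and
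\eqref{Disc}. There are $O(\log(2/\delta))$ such values of $d$.
\item If $d>\delta$, the kernel is $O((\lambda/d)^{1/2})$. We use Young's
inequality, and \eqref{Disc} with $d$ in place of $\delta$. This gains a factor
$\lambda^{1/2}(\delta/d)^{1/2}$, so the sum is dominated by $d\simeq\delta$.
\item If $d<\delta^{1/\nu}$, we use the proof of (i) with the roles of $F_0$
and $F_1$ exchanged. The required weak Morrey bound on $F_1$ holds by
interpolation, and we get $O(\delta)$.
\end{itemize}
The last argument also covers the case $\delta>2c_0$. The sums in $K$ and
$\lambda$ converge, and (ii) follows.
\end{proof}

We will often use the following consequence of (i). If
$\|u_0\|_{C_0}\le R^{-c}$ and $\|u_0\|_W\le R$, with $0<c\le1\le R$, then the
sum over $d$ is $O(R^{-c}\log(2R))$.

\section{The $L^2$-type norm}\label{SecEnergy}

From now on the initial time is $t=1$. We set $\alpha=\eta\nu/10$ and
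$\kappa=0.55\alpha$. We take for $n$ a multiple of $10$ which is large compared
with $1/\alpha$, and we set $m=4n/5$. The symbol $m^+$ denotes any index of the
form $m+C_0$. Only finitely many such indices occur, so we may assume that
$m^+-m\le\alpha n/10^4$. Define
\begin{equation*}
E(t)=\sum_{j+l\le n}\|\partial_t^j\Omega^lz(t)\|_{H^{\frac34+\frac32(n-j-l)}},
\end{equation*}
which controls $\|z(t)\|_n$. At the initial time,
\begin{equation}\label{Data}
E(1)+\|f(1)\|_{\cM}+\Big(\int\jp x\,\mathsf e(1)\,dx\Big)^{1/2}\lesssim\eps_0.
\end{equation}
Indeed, time derivatives are computed from \eqref{Eqz}, and each costs $3/2$
derivatives. The Morrey bound holds because $a(r)\simeq r^{-1/2}$ near $0$,
while $\hat h_0$ and $\Omega\hat h_0$ belong to $H^1\subset L^{10}$. The last
term is bounded by the weighted version of the proof of Lemma \ref{LemExp}.

Let $\eps_0\le\eps\ll1$. We assume that the solution exists on $[1,t^*]$ and
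satisfies
\begin{equation}\label{Boot}
E(t)\le\eps t^{\alpha/100},\qquad
\|f_{I,\tau}\|_m\le\eps T^{-\alpha},\qquad
\|f_{I,\tau}\|_{\cM}\le\frac{\eps}{\log^2(2T)}
\end{equation}
for all dyadic $T\ge1$, all intervals $I=[t_0,t_1]\subset[T,2T]\cap[1,t^*]$,
and all $|\tau|\le\mu_0$. This section improves the first of these bounds.

\begin{proposition}\label{PropEnergy}
Under \eqref{Boot}, we have $E(t)\lesssim\eps_0t^{C\eps}$ on $[1,t^*]$.
\end{proposition}

\subsection{Decay of the solution}

Interpolating the first two bounds in \eqref{Boot} gives
$\|f_{I,0}\|_{9n/10}\lesssim\eps T^{-\alpha/3}$. Summing over $T$, we find
\begin{equation}\label{Bounded}
\|f(t)\|_{9n/10}+\|f(t)\|_{\cM}+\|f(t)\|_{m^+,W}\lesssim\eps.
\end{equation}
For the last term, restrict $f$ to the frequencies with $\Lambda(r)\in J$. The
result is $O(\eps|J|^{\underline\theta})$ in $L^2$, and we interpolate with the
first term. Next, $\|f_{I,\tau}\|_{9n/10}\lesssim\eps T$ after an integration by
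parts. Interpolation, together with \eqref{Multi} and \eqref{HY}, gives
\begin{equation}\label{Modul}
\|f_{I,\tau}\|_{m^+}\lesssim\eps T^{-0.99\alpha},\qquad
\|f_{I,\tau}\|_{m^+,W}\lesssim\eps T.
\end{equation}

The convergence of the profile implies that it is localized in space.

\begin{lemma}\label{LemLoc}
For $R\ge1$, the function $f_R=\Pi_R\big(\chi(|x|/R)f(t_0)\big)$ satisfies
\begin{equation*}
\|f(t_0)-f_R\|_{m^+}\lesssim\eps R^{-0.9\alpha},\qquad
\|f(t_0)-f_R\|_{m^+,W}\lesssim\eps R.
\end{equation*}
\end{lemma}

\begin{proof}
The second bound follows from \eqref{Bounded} and \eqref{HY}. For the first, we
use the local conservation of the energy \eqref{Ham},
\begin{equation*}
\partial_t\mathsf e=\dv\Big(\int_{-1}^h\partial_t\phi\,\nabla_x\phi\,dy
+\beta\frac{\partial_th\,\nabla h}{\sqrt{1+|\nabla h|^2}}\Big).
\end{equation*}
The function $\partial_t\phi$ is harmonic and satisfies the Neumann condition
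at the bottom. Its trace is $O(\eps)$ in $H^1$, by Bernoulli's law. So the flux
is $O(\eps^2)$ in $L^1$, and $\int\jp x\,\mathsf e(t)\,dx\lesssim\eps^2t$. We
apply the trace inequality in $y$ to the horizontal part of the field $V$ of
Lemma \ref{LemExp}, and obtain
\begin{equation*}
\|(h,\nabla\psi)(t)\|_{L^2(|x|\ge R/2)}\lesssim\eps(t/R)^{1/4}.
\end{equation*}

Let $s=\min(t_0,R^{0.95})$. The function $\Pi_Rf(s)$ is obtained from
$(h,\nabla\psi)(s)$ by a multiplier of size $R^{C_0\eta}$. By nonstationary
phase, its kernel has $L^1$ norm $O(R^{-1})$ on $|x|\ge R/2$. Hence
$\Pi_Rf(s)$ is $O(\eps R^{-\eta})$ in $L^2(|x|\ge R)$. By \eqref{Bounded},
$(1-\Pi_R)f(s)$ is $O(\eps R^{-\eta\underline\theta})$ in $L^2$. Interpolating
with \eqref{Bounded}, we get
\begin{equation*}
\|(1-\chi(|x|/R))f(s)\|_{m^+}+\|(1-\Pi_R)f(t_0)\|_{m^+}
\lesssim\eps R^{-\eta\vartheta}\le\eps R^{-\alpha}.
\end{equation*}
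Finally, $\|f(t_0)-f(s)\|_{m^+}\lesssim\eps R^{-0.9\alpha}$ by \eqref{Modul}.
\end{proof}

Let $A(t)=\|z(t)\|_{m,S\cap L^{10}}$, and recall the splitting \eqref{Split}.

\begin{lemma}\label{LemDecay}
The following quantities are $O(\eps T^{-\kappa})$:
\begin{itemize}
\item $\|z^\circ\|_{m^+,S\cap L^{10}}$ in $L^2\cap L^\infty([T/2,4T])$, and
$\|z^\circ\|_{m^+,L^3}$ in $L^\infty([T/2,4T])$;
\item $A$ and $\|z^*\|_{m^+}$ in $L^2\cap L^\infty(I)$.
\end{itemize}
Moreover, $\|\cN\|_{m^+,S}$ and $\|z^*\|_{m^+,S}$ are $O(\eps^2T^{-2\kappa})$
in $L^1(I)$.
\end{lemma}

\begin{proof}
Take $R=T^{2/3}$. By \eqref{Decay}, $e^{-it\Lambda}f_R$ is $O(\eps T^{-0.66})$
in $S$, together with $m^+$ derivatives. By interpolation with $L^2$, it is
$O(\eps T^{-0.52})$ in $L^{10}$ and $O(\eps T^{-0.2})$ in $L^3$. The rest of
$z^\circ$ is a superposition of modulated free waves. By Lemma \ref{LemLoc} and
\eqref{Modul}, its total size is $O(\eps T^{-0.6\alpha})$. So \eqref{Strich}
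and Sobolev's inequality give the bounds for $z^\circ$.

By \eqref{Multi} and \eqref{Bounded}, $\|\cN\|_{m^+}\lesssim\eps A$. Hence
\begin{equation*}
\|z^*(t)\|_{m^+}\lesssim\eps\int_I\jp{t-s}^{-2}A(s)\,ds.
\end{equation*}
Since $A\lesssim\|z^\circ\|_{m,S\cap L^{10}}+\|z^*\|_{m^+}$ and $\eps$ is
small, the bounds for $A$ and $z^*$ follow.

Finally, \eqref{Multi} gives
$\|\cN\|_{l,S}\lesssim\|z\|^2_{l+C_0,S\cap L^{10}}$. For frequencies $M\le1$,
this uses the factor $M^{1/2}$ in \eqref{Multi} with $p=10$, and Bernstein's
inequality. The bound carries over to $z^*$, because $e^{-is\Lambda}P_M$ has
norm $O(\jp s^{C_0}\jp M^{C_0})$ on $L^\infty$.
\end{proof}

\subsection{The cubic terms in the energy}

For a function $w$ on $\R\times\R^2$, define the modulation cutoff
\begin{equation*}
\Gamma_{\le\mu}w=e^{-it\Lambda}\big(\varphi_\mu*_te^{it\Lambda}w\big).
\end{equation*}
For $M\ge1$, we call $w\in L^2_{t,x}$ an \emph{$M$-wave} if its spatial
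spectrum lies in $\jp\xi\simeq M$ and, for all $s\in\R$,
\begin{equation}\label{Wave}
\|w\|_{L^\infty_tL^2_x}\lesssim1,\qquad
\|e^{is\Lambda}w(\cdot+s)-w\|_{L^2_{t,x}}\lesssim|s|M+|s|^{1/2}M^{3/4}.
\end{equation}
Let $\mu$ range over $\mu_0,\mu_0/2,\mu_0/4,\dots$, and let $\mu_M$ be the
largest of these numbers that does not exceed $\mu_0M^{1/2}/T$. For an
$M$-wave, we set $\Gamma_\mu=\Gamma_{\le\mu}-\Gamma_{\le\mu/2}$ when
$\mu>\mu_M$, and $\Gamma_{\mu_M}=\Gamma_{\le\mu_M}$. We define
\begin{equation*}
\|w\|_X=\sup_{\mu_M\le\mu\le\mu_0}\mu^{1/2}\|\Gamma_\mu w\|_{L^2_{t,x}}.
\end{equation*}
By the Cauchy-Schwarz inequality in $\tau$,
\begin{equation}\label{Super}
\Gamma_\mu w=\int_{|\tau|\le\mu}e^{i\tau t}e^{-it\Lambda}u_\tau\,d\tau,\qquad
\int\|u_\tau\|_{L^2}\,d\tau\lesssim\|w\|_X.
\end{equation}

\begin{lemma}\label{LemCubic}
Let $\tilde z=(-i\Lambda)^j\Omega^lz$ with $j+l\le n/2$. Let $w_1$ be an
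$M_1$-wave vanishing for $t\notin I$, and let $w_2$ be an $M_2$-wave. Define
$M$ and $\varrho$ as in Lemma \ref{LemNF}, and assume that $M\le T^2$. Then
\begin{equation*}
\Big|\int_I\jp{Q(\tilde z,w_1),w_2}\,dt\Big|\lesssim
\eps\varrho^{1/2}\big(\|w_1\|_X\|w_2\|_X+T^{-\kappa}M^{3/2}\big).
\end{equation*}
\end{lemma}

\begin{proof}
The function $\tilde z$ carries at most $3n/4$ derivatives. So all the
preceding bounds apply to it and to its parts, which we also mark with a tilde.
Every estimate below gains the factor $\varrho$, at the cost of derivatives of
$\tilde z$. This allows us to replace powers of $M_1,M_2$ by powers of $M$, and
we do not display it. We write $q=\Phi b+q'$.

\medskip
\textbf{Step 1. The term $\Phi b$.} Let $w_j'=\Gamma_{\le M^{1/2}}w_j$. By
\eqref{Wave},
\begin{equation*}
\|w_j-w_j'\|_{L^2_{t,x}}\lesssim M^{1/2},\qquad
\|\cL w_j'\|_{L^2_{t,x}}\lesssim M.
\end{equation*}
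By \eqref{Holder} for $q-q'$ and Lemma \ref{LemDecay}, replacing $w_j$ by
$w_j'$ costs $O(\eps T^{-\kappa}M^{3/2})$. Now
\begin{equation*}
\frac d{dt}\cT_b(\tilde z,w_1',w_2')+i\cT_{\Phi b}(\tilde z,w_1',w_2')
\end{equation*}
is the sum of the three terms obtained by applying $\cL$ to one argument of
$\cT_b$. We integrate over $I$. The boundary terms and the term with
$\cL\tilde z$ are $O(\eps T^{-\kappa}M^{1/2})$. The other two terms are
$O(\eps T^{-\kappa}M^{3/2})$.

\medskip
\textbf{Step 2. Reduction to small modulations.} Let $\chi_1$ be smooth, equal
to $1$ on $[1,2]$ and supported in $[1/2,4]$. Let
$\zeta=\varphi_{\mu_0}*\chi_1(\cdot/T)$. Then $\|\hat\zeta\|_{L^1}\lesssim1$
and $\zeta(t)=\chi_1(t/T)+O((T+|t|)^{-10})$.

In the term with symbol $q'$, we first replace $\tilde z$ by
$\zeta\tilde z^\circ$. By Lemma \ref{LemDecay}, this costs
$O(\eps T^{-\kappa}M^{1/2})$. Since $w_1$ vanishes outside $I$, we may now
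integrate over $\R$. We then replace $w_j$ by $\Gamma_{\le\mu_0}w_j$. The
difference is $O(M)$ in $L^2_{t,x}$, so this costs
$O(\eps T^{-\kappa}M^{3/2})$. What remains is
\begin{equation}\label{Pairs}
\sum_{\mu_1,\mu_2}\int_\R\zeta\,
\cT_{q'}(\tilde z^\circ,\Gamma_{\mu_1}w_1,\Gamma_{\mu_2}w_2)\,dt.
\end{equation}

\medskip
\textbf{Step 3. Summation over modulations.} We divide by
$\|w_1\|_X\|w_2\|_X$. By \eqref{qprime} and \eqref{Super}, Theorem
\ref{MultThm}(i) applies to each term of \eqref{Pairs}. In view of
\eqref{Modul}, the modulated part of $\tilde z^\circ$ contributes
$O(\eps T^{-0.99\alpha}\log^4(2T))$ in total.

For the free part, the splitting depends on the pair $(\mu_1,\mu_2)$. Set
\begin{equation*}
R=\big(\max(\mu_1,\mu_2)/\mu_M\big)^{1/2}\in[1,T^{1/2}],
\end{equation*}
and write $f(t_0)=f_R+(f(t_0)-f_R)$. By \eqref{Decay} and \eqref{Holder}, the
first piece contributes at most
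\begin{equation*}
C\eps M^{1/2}R^{0.51}T^{-1}(\mu_1\mu_2)^{-1/2}\lesssim\eps R^{-0.49}.
\end{equation*}
By Lemma \ref{LemLoc} and Theorem \ref{MultThm}(i), the second piece
contributes $O(\eps R^{-0.9\alpha}\log(2R))$. Each dyadic value of $R^2$ comes
from $O(\log(2R))$ pairs. Hence the sum is $O(\eps)$.
\end{proof}

\subsection{The Energy estimate}

\begin{proof}[Proof of Proposition \ref{PropEnergy}]
Let $w$ range over the functions $\partial_t^j\Omega^lz$ with $j+l\le n$. Set
$s(w)=3/4$ if $j+l=n$, and $s(w)=9/4$ otherwise, so that
$\|w\|_{H^{s(w)}}\le E$. The Hessian of $\mathcal H$ at $z(t)$ is the symmetric
operator $\mathsf H=\Lambda+iD\cN(z)$. By \eqref{Multi}, $\mathsf H-\Lambda$
has norm $O(A)$ from $H^{3/4}$ to $H^{-3/4}$. Therefore
\begin{equation*}
\mathcal E=\sum_w\big(\jp{\mathsf Hw,w}+\|w\|_{L^2}^2\big)
\simeq\sum_w\|w\|_{H^{3/4}}^2.
\end{equation*}
The terms $\|w\|_{L^2}^2$ play the role of the negative Sobolev norm in
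\cite{GP}.

\medskip
\textbf{Step 1. Time derivatives control space derivatives.} Give weight $3/2$
to $\partial_t$ and $\Omega$, and weight $1$ to $\partial_1,\partial_2$. For
derivatives of weight at most $3n/4+1$, we have
\begin{equation}\label{Convert}
\|\partial^\gamma\partial_t^j\Omega^lz
-\partial^\gamma(-i\Lambda)^j\Omega^lz\|_{W^{6,\infty}}\lesssim A^2.
\end{equation}
This follows from \eqref{Eqz} and \eqref{Multi} by induction on $j$, in the
spaces $B^s_\infty$ with $s\ge10$. Each step costs $3/2$ derivatives.

For $j+l<n$ and $s=\frac34+\frac32(n-1-j-l)$, the equation gives
\begin{equation*}
\|w\|_{H^{s+3/2}}\lesssim\|\partial_tw\|_{H^s}+\|w\|_{L^2}
+\|\partial_t^j\Omega^l\cN\|_{H^s}.
\end{equation*}
In the last term we distribute $\lfloor s\rfloor$ derivatives, and take for
$u_1$ the factor of greatest weight. By \eqref{Multi} and \eqref{Convert}, this
term is $O(AE)=O(\eps E)$. A descending induction on $j$ then gives
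$E^2\simeq\mathcal E$.

\medskip
\textbf{Step 2. The modulation norms.} Let $\bar E=\sup_IE$. We differentiate
\eqref{Eqz} and use \eqref{Convert} to get
\begin{equation}\label{Eqw}
\cL w=\sum Q(\tilde z,w')+F,\qquad\|F\|_{H^{s(w)-3/2}}\lesssim A^2E.
\end{equation}
The sum is finite. Each $\tilde z$ is as in Lemma \ref{LemCubic}, and each $w'$
belongs to our family and satisfies $s(w')\ge s(w)$. Define
\begin{equation*}
w_M=\mathbf 1_I(t)\,M^{s(w)}P'_Mw/\bar E.
\end{equation*}
By \eqref{Holder} and Lemma \ref{LemDecay}, $\cL w_M$ is the sum of two terms.
The first has norm $O(M)$ in $L^2_{t,x}$. The second is an $L^2$-valued measure
of mass $O(M^{3/2})$, which contains $F$ and the jumps at the ends of $I$.
Integrating over $[t,t+s]$ and using $\min(1,x)\le\sqrt x$ for the second term,
we obtain \eqref{Wave}. So $w_M$ is an $M$-wave.

We claim that
\begin{equation}\label{Xbound}
\|w_M\|_X^2\lesssim D_M:=M^{1/2}+T^{-\kappa}M^{3/2}.
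\end{equation}
Let $x=\sup_{w,M}\|w_M\|_X^2/D_M$, which is finite. The lowest modulation
contributes $O(\mu_MT)=O(M^{1/2})$, and it is the only one if $M\ge T^2$. For
$\mu>\mu_M$, write
\begin{equation*}
\mu\|\Gamma_\mu w_M\|^2_{L^2_{t,x}}=\int\jp{\cL w_M,w_2}\,dt,\qquad
w_2=-\mu\cL^{-1}\Gamma_\mu^2w_M.
\end{equation*}
The profile of $w_2$ is the convolution in time of the profile of $w_M$ with a
kernel bounded in $L^1$. Thus $w_2$ is an $M$-wave, and
$\|w_2\|_X\lesssim\|w_M\|_X$. The measure contributes
$O(1+T^{-2\kappa}M^{3/2})$.

In the quadratic terms of \eqref{Eqw}, we decompose $w'$ into the pieces
$w'_{M_1}$ and apply Lemma \ref{LemCubic}. The factor $\varrho^{1/2}$ makes the
sum over $M_1$ converge. We obtain $x\lesssim1+\eps x$, which proves
\eqref{Xbound}.

\medskip
\textbf{Step 3. The energy identity.} Write $\partial_tw=-i\mathsf Hw+F_w$. The
term $F_w$ has the same form as the right side of \eqref{Eqw}, but it contains
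only factors with $j+l<n$. So all the $w'$ occurring in it have $s(w')=9/4$, and
its remainder is $O(A^2E)$ in $H^{3/4}$. Since $\mathsf H$ is symmetric,
\begin{equation*}
\frac{d\mathcal E}{dt}=\sum_w\Big(\jp{(\partial_t\mathsf H)w,w}
+2\jp{\mathsf Hw,F_w}+2\jp{\cL w,w}\Big).
\end{equation*}
By \eqref{Multi} and \eqref{Convert}, this is $O(A^2E^2)$ plus a finite
combination of terms of the three forms
\begin{equation*}
\jp{Q(\tilde z,w),iw},\qquad
\jp{Q(\tilde z,w'),\Lambda w}\ \text{ with }s(w')=\tfrac94,\qquad
\jp{Q(\tilde z,w'),w}.
\end{equation*}
In each of them, the last two factors are bounded by $E$ in Sobolev spaces
whose indices add up to at least $3/2$.

We decompose these two factors dyadically. For $M\le T^2$ we use Lemma
\ref{LemCubic} and \eqref{Xbound}. For $M>T^2$ we use \eqref{Holder}. The
integral over $I$ is then bounded by a constant times
\begin{equation*}
\eps\bar E^2\Big(\sum_{M\le T^2}M^{-3/2}D_M
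+T^{1/2}\sum_{M>T^2}M^{-1/2}\Big)\lesssim\eps\bar E^2.
\end{equation*}
Hence $\sup_I\mathcal E\le(1+C\eps)\mathcal E(t_0)$. We iterate over dyadic
intervals and use \eqref{Data}.
\end{proof}

\section{The profile bounds and end of the proof}\label{SecEnd}

\subsection{Estimating the profile}

\begin{proposition}\label{PropProfile}
Under \eqref{Boot}, we have
\begin{equation*}
\|f_{I,\tau}\|_m\lesssim\eps^2T^{-\alpha},\qquad
\|f_{I,\tau}\|_{\cM}\lesssim\eps^2\log^{-2}(2T).
\end{equation*}
\end{proposition}

\begin{proof}
Let $\zeta=\varphi_{\mu_0}*\mathbf 1_I$, so that
$\|\hat\zeta\|_{L^1}\lesssim\log(2T)$. We write
\begin{equation*}
f_{I,\tau}=v+\int_\R e^{-i\tau t}e^{it\Lambda}\mathcal R\,dt,\qquad
v=\int_\R\zeta(t)e^{-i\tau t}e^{it\Lambda}Q(z^\circ,z^\circ)\,dt,
\end{equation*}
where
\begin{equation*}
\mathcal R=\mathbf 1_I\big[\cN-Q(z,z)\big]+\mathbf 1_IQ(z^*,2z^\circ+z^*)
+(\mathbf 1_I-\zeta)Q(z^\circ,z^\circ).
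\end{equation*}
We apply \eqref{Multi} to these three terms, with the exponents
$(2,10,\infty,\dots)$, $(2,10)$ and $(10/3,10/3)$ respectively. The function
$\mathbf 1_I-\zeta$ decays rapidly away from the ends of $I$, and
$\|z^\circ(t)\|_{m^+}\lesssim\eps$ for all $t$. So Lemma \ref{LemDecay} gives
\begin{equation*}
\int_\R\|\mathcal R\|_{m^+,L^{5/3}}\,dt\lesssim\eps^2T^{-2\kappa}.
\end{equation*}
Since $2\kappa>\alpha$, this is acceptable in both norms, by Sobolev's
inequality and \eqref{HY}.

We turn to $\|v\|_m$. By the Leibniz rule, it suffices to bound $v$ in $L^2$
when each input carries up to $m$ derivatives. These inputs satisfy all our
bounds with $C_0$ further derivatives, and we keep the notation $z^\circ$ for
them. By \eqref{Defq}, Theorem \ref{MultThm}(i) applies by duality, with either
input as $u_0$. Let $\xi_1,\xi_2$ be the frequencies of the inputs. We split
$q$ smoothly into three parts.

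\medskip
\textbf{Case 1. $\max(r_1,r_2)\gtrsim T^\eta$.} One more derivative gains
$T^{-\eta}$. By \eqref{Bounded} and \eqref{Modul}, the contribution is
$O(\eps^2T^{-\eta}\log^C(2T))$.

\medskip
\textbf{Case 2. $|\xi_1\wedge\xi_2|\lesssim T^{-\eta}$.} By \eqref{Heron},
$\sd\lesssim T^{-\eta/2}$. If one of the inputs is the free part of $z^\circ$,
we take it as $u_0$ and use its $W$ norm. This gives
$O(\eps^2T^{-\eta\nu/2}\log(2T))$, and $\eta\nu/2=5\alpha$. If both inputs are
modulated parts, \eqref{Modul} gives $O(\eps^2T^{-1.98\alpha}\log^C(2T))$.

\medskip
\textbf{Case 3. $r_1,r_2\lesssim T^\eta$ and
$|\xi_1\wedge\xi_2|\gtrsim T^{-\eta}$.} All three sides are now
$\gtrsim T^{-2\eta}$. Let $R=T^{2/3}$, and split each input into
$e^{-it\Lambda}f_R$ and a remainder. By Lemma \ref{LemLoc} and \eqref{Modul},
the interaction of the two remainders contributes
$O(\eps^2T^{-1.2\alpha}\log^C(2T))$.

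Suppose that one input, say the first, is $e^{-it\Lambda}f_R$. The times
outside $[T/2,4T]$ are negligible. For fixed output frequency, we integrate by
parts with the rotation field $\Omega_{\xi_2}$. It satisfies
\begin{equation*}
|\Omega_{\xi_2}\Lambda(r_1)|=\frac{\Lambda'(r_1)}{r_1}|\xi_1\wedge\xi_2|
\gtrsim T^{-2\eta}.
\end{equation*}
A derivative costs $RT^{C_0\eta}$ on $\hat f_R$ and $T^{C_0\eta}$ on the
symbols. On the second input it acts as $\Omega$. So each integration by parts
gains $T^{-1/3+C_0\eta}\le T^{-1/4}$. After twelve of them, Young's inequality
bounds the contribution by $O(\eps^2T^{-1})$.

\medskip
We have proved that $\|v\|_m\lesssim\eps^2T^{-\alpha}$. It remains to bound
\begin{equation*}
\delta^{-\theta(y)}\log^4(2/\delta)\|v^\sharp\|_{L^2(y-\delta,y+\delta)}.
\end{equation*}
If $\delta\ge T^{-\alpha}$, this is $O(\eps^2T^{-\alpha/2})$, by the estimate
just proved.

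If $\delta\le T^{-\alpha}$, we use Theorem \ref{MultThm}(ii). By \eqref{Boot},
\eqref{Bounded} and the bound on $\|\hat H\|_{L^1}$, the waves that make up
$z^\circ$ have total size $O(\eps)$ in the norms of that theorem. We obtain
\begin{equation*}
\eps^2\log(2T)\log^{-3}(2/\delta)\lesssim\eps^2\log^{-2}(2T).\qedhere
\end{equation*}
\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Theorem \ref{MainThm}]
Take $\eps=C_1\eps_0$, with $C_1$ large, and then take $\bar\eps$ small. By
Lemma \ref{LemLocal} and \eqref{Data}, the solution exists and satisfies
\eqref{Boot} for $t^*$ close to $1$. The best constants in \eqref{Boot} depend
continuously on $t^*$, by \eqref{Multi} and \eqref{HY}.

Propositions \ref{PropEnergy} and \ref{PropProfile} show that \eqref{Boot}
implies the same bounds with $\eps/2$ in place of $\eps$. By \eqref{Bounded},
$\|z\|_{W^{6,\infty}}$ remains small. Lemma \ref{LemLocal} then shows that the
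solution is global and satisfies \eqref{Boot} for all times.

The bound on $\|z\|_n$ is Proposition \ref{PropEnergy}. Since
$\|(h,\nabla\psi)\|_{W^{3,\infty}}\lesssim A$, the decay estimates follow from
Lemma \ref{LemDecay}. Finally, we sum the second bound in \eqref{Boot} over
dyadic intervals, with $\tau=0$. This shows that $f(t)$ converges in the norm
$\|\cdot\|_m$, at the rate $t^{-\alpha}$. A translation in time gives the
theorem as stated.
\end{proof}

\end{document}
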